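\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb C}
\nc{\Z}{\mathbb Z}
\nc{\cA}{\mathcal A}
\nc{\cE}{\mathcal E}
\nc{\cF}{\mathcal F}
\nc{\cG}{\mathcal G}
\nc{\cH}{\mathcal H}
\nc{\cI}{\mathcal I}
\nc{\cL}{\mathcal L}
\nc{\cM}{\mathcal M}
\nc{\cN}{\mathcal N}
\nc{\cO}{\mathcal O}
\nc{\cQ}{\mathcal Q}
\nc{\cR}{\mathcal R}
\nc{\cS}{\mathcal S}
\nc{\cV}{\mathcal V}
\nc{\cY}{\mathcal Y}
\nc{\hE}{\widehat{\cE}}
\nc{\hR}{\widehat{\cR}}
\nc{\hM}{\widehat{\cM}}
\nc{\hN}{\widehat{\cN}}
\nc{\hY}{\widehat{\cY}}
\nc{\fg}{\mathfrak g}
\nc{\hg}{\widehat{\fg}}
\nc{\oh}{\mathrm H}
\nc{\D}{\mathrm D}
\nc{\cext}{\mathcal E\mathit{xt}}
\nc{\chom}{\mathcal H\mathit{om}}
\nc{\crhom}{\mathrm R\mathcal H\mathit{om}}
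\nc{\Per}{\mathcal P\mathit{er}}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Hartogs phenomenon for microdifferential systems]
{On the Hartogs phenomenon for microdifferential systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This note carries the codimension-three theorem of Kashiwara and Vilonen
from holonomic to coherent microdifferential systems, and from analytic
subsets to closed sets of small measure and to Hartogs figures.
We also show by examples that the two hypotheses left in the main theorem
are needed.

Let $X$ be a complex manifold of dimension $n$ and let $\Omega$ be an open
subset of the projective cotangent bundle $P^*X$, which has dimension
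$m=2n-1$. We write $\cE$ for the ring of microdifferential operators on
$P^*X$ and $\hE$ for its formal version. (The zero section of $T^*X$ is
usually brought into this setting by a dummy variable. As in \cite{KV2},
we stay away from it.) For a Legendrian subvariety $\Lambda\subset\Omega$
let $\Per_\Lambda$ be the stack of regular holonomic $\cE$-modules
supported on $\Lambda$, that is, of microlocal perverse sheaves with
complex coefficients. Let $Z\subset\Lambda$ be a closed analytic subset.
By \cite{KK},
\begin{equation}
\text{$\Per_\Lambda(\Omega)\to\Per_\Lambda(\Omega-Z)$ is fully faithful
if $\dim Z\le n-3$.}
\end{equation}
The codimension-three theorem, announced in \cite{KV1} and proved in
\cite{KV2}, says that
\begin{equation}\label{KV}
\text{$\Per_\Lambda(\Omega)\to\Per_\Lambda(\Omega-Z)$ is an equivalence
if $\dim Z\le n-4$.}
\end{equation}
The paper \cite{KV2} covers all holonomic $\cE$- and $\hE$-modules which
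have a lattice, and Petit \cite{P} proved the analogue for holonomic
DQ-modules. These proofs push the module forward by a map which is finite
on $\Lambda$ and obtain a coherent module over a commutative ring.
That reduction depends on the support being Legendrian.

Recall that a coherent $\cE$-module is {\em good} if it has an
$\cE(0)$-lattice on a neighborhood of each compact set. We write $\cH^k$
for the $k$-dimensional Hausdorff measure. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge4$ and let $Z$ be a closed subset of $\Omega$ with
$\cH^{2n-6}(Z)=0$. Restriction from $\Omega$ to $\Omega-Z$ is fully
faithful on coherent $\cE$-modules, and every good coherent $\cE$-module on
$\Omega-Z$ extends to a coherent $\cE$-module on $\Omega$.
On regular holonomic modules restriction is an equivalence, and so is
$\Per_\Lambda(\Omega)\to\Per_\Lambda(\Omega-Z)$.
\end{thm}

An analytic set of dimension at most $n-4$ satisfies the hypothesis, so
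this contains \eqref{KV}. The module need not be holonomic, and its support
is not assumed to extend.

Modules with larger support can be extended across larger sets.
For $0\le q\le m-2$ consider the condition
\begin{equation}\tag{$\mathrm G_q$}
\codim\Supp\cext^k_{\cE}(\cM,\cE)\ge k+2\qquad\text{for all }k\ge m-q-1 .
\end{equation}
It holds for every coherent module if $q\le n-3$, because $\cext^k$
vanishes for $k>n$. It holds for $q=\dim\Supp\cM-2$ if $\cM$ is
Cohen--Macaulay. For such a module the next theorem therefore removes
analytic sets of codimension three in the support, whatever its dimension.

\begin{thm}\label{closed}
Let $1\le q\le m-2$, let $Z\subset\Omega$ be closed with $\cH^{2q}(Z)=0$,
and let $j\colon\Omega-Z\to\Omega$ be the inclusion. If $\cM$ is a good
$\cE$-module on $\Omega-Z$ satisfying $(\mathrm G_q)$, then $j_*\cM$ is
coherent. It is the unique coherent extension of $\cM$ satisfying
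$(\mathrm G_q)$.
\end{thm}

We deduce this from a theorem of Hartogs type. A {\em chart} is the subset
$\{\xi_n\ne0\}$ of $P^*X$ over a coordinate neighborhood in $X$.
Put $p=m-q$. Let $(z,w)\in\C^q\times\C^p$ be arbitrary holomorphic
coordinates which identify an open subset $\Delta$ of a chart with the
unit polydisc. They need not be related to the contact structure.
A {\em Hartogs figure} of order $q$ is a set
\[
H=\{(z,w)\in\Delta\mid \|z\|<a\ \text{ or }\ \|w\|>b\},\qquad 0<a,b<1,
\]
where $\|\ \|$ is the maximum norm.

\begin{thm}\label{hartogs}
Let $1\le q\le m-2$. Restriction from $\Delta$ to $H$ is an equivalence
between the categories of good $\cE$-modules satisfying $(\mathrm G_q)$.
In particular, if $q\le n-3$, every good $\cE$-module on $H$ extends
uniquely to a good $\cE$-module on $\Delta$.
\end{thm}

Theorems \ref{closed} and \ref{hartogs} hold for $\hE$ as well.
One would like to drop goodness from Theorem~\ref{main}. This is
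impossible, even when $Z$ is a point.

\begin{thm}\label{sharp}
{\rm(a)} For every $n\ge4$ there is a coherent $\cE$-module on a punctured
neighborhood of a point of $P^*\C^n$ which has no coherent extension.

{\rm(b)} For every $n\ge3$ there is a regular holonomic $\cE$-module,
defined off a submanifold of dimension $n-3$ of a chart, which has no
coherent extension.
\end{thm}

By (b), ``measure zero'' in Theorem~\ref{main} cannot be weakened to
``locally finite measure''. We claim no novelty for (b): the example
violates one of the relations in the quiver description of \cite{GGM}.

Following \cite{KV1,KV2}, we treat the formal case first and then pass to
the convergent one, but each step needs a different argument. In the first,
the theorem of Trautmann, Frisch--Guenot and Siu used there is replaced by
Siu's Hartogs theorem \cite{Si1,Si2}. We use it to show that the
obstructions to lifting sections form a finitely generated module.
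In the second, the Oka principle is replaced by a normalization of twisting
cochains, in the sense of Toledo and Tong \cite{TT}. The slicing of sets of
small Hausdorff measure goes back to Shiffman \cite{Sh}.

\section{The set up}

Theorems \ref{main} and \ref{closed} are local, so we fix a chart, with
coordinates $x_1,\dots,x_n$ and $\eta_i=\xi_i/\xi_n$ for $i<n$.
Throughout, $p=m-q\ge2$. Put $t=\partial_n^{-1}$, $\cR=\cE(0)$ and
$\hR=\hE(0)$. A section of $\hR$ is a series $\sum_{k\ge0}f_kt^k$ with
$f_k\in\cO$, whose total symbol is $\sum f_k(x,\eta)\xi_n^{-k}$. It belongs
to $\cR$ if locally $|f_k|\le C^{k+1}k!$. We have $t\cR=\cR t$,
$\cR/t\cR=\cO$ and $\cE=\cR[t^{-1}]$, and likewise for $\hR$.
Conjugation by $t$ is the identity modulo $t$. A lattice of an $\cE$-module
is a coherent $\cR$-submodule which generates it. We write
$\hM=\hE\otimes_\cE\cM$.

Let $\cA$ be one of the rings $\cO,\cR,\hR,\cE,\hE$. A coherent
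$\cA$-module $\cY$ has {\em grade} $\ge g$ if $\cext^i(\cY,\cA)=0$ for
$i<g$. We use the following standard facts; see \cite[Chapter II]{SKK},
\cite{Sch} and \cite[Chapter VIII, Appendices III and IV]{Bj}.

\begin{enumerate}
\item These rings are coherent and Noetherian, and $t$ lies in the Jacobson
radical of the stalks of $\cR$ and $\hR$. The formal rings are faithfully
flat over the convergent ones. Coherent submodules and quotients of good
modules are good.
\item The stalks are Auslander regular, of global dimension at most $m+1$.
In particular $\cext^k(\cY,\cA)$ has grade $\ge k$, and the modules of grade
$\ge g$ are closed under subquotients and extensions.
\item Over $\cO$, $\cE$ and $\hE$ the grade is the codimension of the
support. The grade of an $\cO$-module over $\hR$ is its grade over $\cO$
plus one. Each component of the support of a coherent $\cE$- or
$\hE$-module has dimension at least $n-1$.
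\item A lattice $\cN$ of an $\hE$-module is complete:
$\cN=\varprojlim\cN/t^k\cN$.
\end{enumerate}
Two lattices of a module are locally commensurable. Hence, if $\cM$ is a
coherent $\cE$-module and $\hN$ is any lattice of $\hM$, then
\begin{equation}\label{intersect}
\text{$\cN=\cM\cap\hN$ is a lattice of $\cM$, and $\cM/\cN=\hM/\hN$.}
\end{equation}

For any $\cA$, condition $(\mathrm G_q)$ will mean that $\cext^k(\cM,\cA)$
has grade $\ge k+2$ for all $k\ge p-1$. It implies $(\mathrm G_{q-1})$.
The following variant of the usual bidual construction forces it.
Write $\D=\crhom(\,\cdot\,,\cA)$.

\begin{lem}\label{hull}
For a coherent $\cA$-module $\cM$ put $G=\D\,\tau^{\le p-2}\D\cM$ and
$\cM^\sharp=\oh^0(G)$.
\begin{enumerate}
\item[(i)] We have $\oh^i(G)=0$ for $i<0$. The kernel of $\cM\to\cM^\sharp$
has grade $\ge p-1$ and the cokernel has grade $\ge p$. Both vanish where
$\cM$ satisfies $(\mathrm G_q)$.
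\item[(ii)] If $\cY$ has grade $\ge p-1$ then $\chom(\cY,\cM^\sharp)=0$.
If $\cY$ has grade $\ge p$ then $\cext^1(\cY,\cM^\sharp)=0$.
\item[(iii)] $\cM^\sharp$ satisfies $(\mathrm G_q)$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a triangle $C\to\cM\to G$ with $C=\D\,\tau^{\ge p-1}\D\cM$.
The module $\oh^i(C)$ is filtered by subquotients of
$\cext^{i+k}(\cext^k(\cM,\cA),\cA)$ with $k\ge p-1$. So it has grade
$\ge i+p-1$, it vanishes for $i<0$, and under $(\mathrm G_q)$ it vanishes
for $i\le1$. If $\cY$ has grade $\ge g$, then
\[
\crhom(\cY,G)=\crhom(\tau^{\le p-2}\D\cM,\D\cY)
\]
lies in degrees $\ge g-p+2$. Taking $\cY=\oh^{-1}(G)\subset\oh^0(C)$ gives
$\oh^{-1}(G)=0$. Now (i) and (ii) follow. Finally $\D G$ lies in degrees
$\le p-2$, so $\cext^k(\cM^\sharp,\cA)=\oh^{k+1}(\D\,\tau^{\ge1}G)$ for
$k\ge p-1$. This is filtered by subquotients of
$\cext^{k+1+i}(\oh^i(G),\cA)$ with $i\ge1$, which proves (iii).
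\end{proof}

The construction commutes with inverting $t$, so it preserves goodness.
We regard all coherent $\cO$-modules as good. Our main tool from several
complex variables is the following; see \cite{Si1} and
\cite[Chapter 7]{Si2}.

\begin{thm}[Siu]\label{siu}
Let $\cF$ be a coherent $\cO$-module on a Hartogs figure $H$ of order $q$.
Assume that $\cF$ equals its $q$-th absolute gap sheaf, that is,
\begin{equation}\label{gap}
\text{$\cF(U)=\cF(U-T)$ for $U$ open, $T\subset U$ analytic,
$\dim T\le q$.}
\end{equation}
Then $\cF$ extends to a coherent $\cO$-module on $\Delta$.
\end{thm}

We also note that
\begin{equation}\label{meets}
\text{every analytic subset of $\Delta$ of dimension $\ge q$ meets $H$.}
\end{equation}
Indeed, a subset which avoids $\{\|w\|>b\}$ is proper, hence finite, over
the $z$-polydisc, and if it has dimension $\ge q$ it maps onto that polydisc.

\section{Symbols on product sets}

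In this section we prove Cartan's Theorems A and B for our rings on product
sets, and compute cohomology on the boundary of a polydisc. The norms we
use are variants of those of \cite{BK,Sj}.

A {\em weight} on a relatively compact open subset $V$ of the chart is a
Lipschitz function $\omega$ on the chart with $0\le\omega\le1$ and
$V=\{\omega>0\}$. For $g\in\cO(V)$ and $f=\sum f_kt^k\in\hR(V)$ put
\[
|g|_k=\sup_V\omega^{2k}|g|,\qquad
\|f\|_\varepsilon=\sum_k\frac{\varepsilon^k}{k!}\,|f_k|_k .
\]
If $\|f\|_\varepsilon<\infty$ then $f\in\cR(V)$. If $f$ is a section of
$t\cR$ near $\overline V$, then $\|f\|_\varepsilon\to0$ as
$\varepsilon\to0$.

\begin{lem}\label{norm}
For small $\varepsilon$ we have
$\|fg\|_\varepsilon\le2\|f\|_\varepsilon\|g\|_\varepsilon$ for all $f,g$.
\end{lem}

\begin{proof}
There is $c>0$ with the following property. For $y=(x,\eta)\in V$ and
$0<\theta\le1$, on the polydisc of radius $c\theta\omega(y)$ about
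$(x;\eta,1)\in T^*X$ we have $\omega\ge(1-\theta/2)\omega(y)$ and
$|\xi_n|\ge1-\theta/2$. Let $|\alpha|=i\ge1$ and take $\theta=i/(k+i)$.
Then $(1-\theta/2)^{-3k}\le e^{3i}$ and $\theta^{-i}\le\binom{k+i}{i}$.
Cauchy's inequality gives, at $\xi_n=1$,
\[
|\partial^\alpha(f_k\xi_n^{-k})|\le
\alpha!\,C^i\binom{k+i}{i}\,\omega^{-2k-i}\,|f_k|_k .
\]
Now $\sum_{|\alpha|=i}\alpha!\le n^ii!$ for $\alpha\in\Z_{\ge0}^n$, and
$i!\binom{k+i}{i}\binom{l+i}{i}\le(k+l+i)!/(k!\,l!)$. So the Leibniz
formula yields $\|fg\|_\varepsilon\le
\sum_{i\ge0}(nC^2\varepsilon)^i\|f\|_\varepsilon\|g\|_\varepsilon$.
\end{proof}

A {\em product set} is a compact subset $K$ of the chart which is a product
of compact subsets of $\C$ for some holomorphic coordinates $y_1,\dots,y_m$
defined near $K$. Modules and sections on a compact set are germs along it.
For a product set,
\begin{equation}\label{acyclic}
\oh^i(K,\cR)=\oh^i(K,\hR)=0\qquad(i>0).
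\end{equation}
Indeed $K$ has a basis of Stein neighborhoods, $\hR$ is a product of copies
of $\cO$, and $f\mapsto\sum f_k\tau^k/k!$ identifies $\cR$, as a sheaf of
vector spaces, with $\cO_{\C^m\times\C}|_{\tau=0}$.

\begin{lem}\label{cartan}
Let $K$ be a product set, $K^\pm=K\cap\{\pm\re y_1\ge0\}$ and
$K^0=K^+\cap K^-$. Let $g\equiv1\bmod t$ be a square matrix over
$\cR(K^0)$. There are matrices $g^\pm\equiv1\bmod t$ over $\cR(K^\pm)$ with
$g^+=g^-g$. The same holds for $\hR$.
\end{lem}

\begin{proof}
Take a small neighborhood $V=\prod V_i$ of $K$. Give it the weight
$\omega=\prod\omega_i$, where $\omega_i$ is a constant multiple of the
distance to $\C-V_i$. For a small $\rho>0$ let $\psi$ be the continuous
function equal to $0$ on $(-\infty,-2\rho]$, to $1$ on $[-\rho,\infty)$, and
affine in between. Put
\[
\omega^\pm=\omega\,\psi(\pm\re y_1),\qquad
\omega^0=\min(\omega^+,\omega^-).
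\]
These are weights on neighborhoods $V^\pm$, $V^0$ of $K^\pm$, $K^0$.
We may assume that $g$ is defined near the closure of $V^0$.

Let $\chi$ be a smooth function of $\re y_1$, equal to $1$ for
$\re y_1\le-\rho/2$ and to $0$ for $\re y_1\ge\rho/2$. For $\zeta\in V_1$
let $\zeta^*$ be a nearest point of $\partial V_1$, chosen measurably.
For $f\in\cO(V^0)$ with $|f|_k<\infty$ put
\[
u(y)=\frac1\pi\int_{V_1}
\Bigl(f\frac{\partial\chi}{\partial\bar y_1}\Bigr)(\zeta,y_2,\dots,y_m)
\Bigl(\frac{\zeta-\zeta^*}{y_1-\zeta^*}\Bigr)^{2k}
\frac{d\lambda(\zeta)}{y_1-\zeta},
\]
with $\lambda$ the Lebesgue measure. Then $\bar\partial u=f\bar\partial\chi$
on $V$. The fraction raised to the power $2k$ has modulus at most
$\omega_1(\zeta)/\omega_1(y_1)$, and $\omega^0=\omega$ on the support of
$\bar\partial\chi$. Hence $\omega^{2k}|u|\le C|f|_k$ with $C$ independent of
$k$. The functions $f^+=\chi f-u$ and $f^-=(1-\chi)f+u$ are holomorphic on
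$V^+$ and $V^-$, their sum is $f$, and $|f^\pm|_k\le C'|f|_k$ for the
weights $\omega^\pm$.

Apply this to the coefficient of $t^k$ for each $k$. We get a linear
splitting $b=b^++b^-$ of symbols, bounded uniformly in $\varepsilon$.
Write $g=1+a$. The equation $b=a-b^-a$ determines $b\equiv0\bmod t$ order by
order. If $a$ is convergent, Lemma~\ref{norm} and the Neumann series show
that $\|b\|_\varepsilon<\infty$ for small $\varepsilon$.
Take $g^\pm=1\pm b^\pm$.
\end{proof}

\begin{prop}\label{AB}
Let $\cN$ be a coherent $\cR$- or $\hR$-module on a product set $K$.
\begin{enumerate}
\item[(A)] Every finite family of sections generating $\cN/t\cN$ on $K$
lifts to a family generating $\cN$ on $K$.
\item[(B)] $\oh^i(K,\cN)=0$ for $i>0$.
\end{enumerate}
Consequently a good $\cE$- or $\hE$-module on $K$ is a quotient of a free
module of finite rank and has no higher cohomology.
\end{prop}

\begin{proof}
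Suppose that (A) holds on $K$ for all $\cN$. By Cartan's Theorem A for
$\cO$, every $\cN$ is then a quotient of a free module, with kernel $\cN'$
say. By \eqref{acyclic}, $\oh^i(K,\cN)=\oh^{i+1}(K,\cN')$ for $i>0$.
As $K$ has finite cohomological dimension, (B) follows.

We prove (A) by induction on the number of real coordinates which are not
constant on $K$. Any lift generates, by Nakayama's lemma, and the case of a
point is clear. Suppose that $\re y_1$ is not constant. By induction the
family lifts near each slice $K\cap\{\re y_1=c\}$. By compactness it
suffices to glue lifts $e^\pm$, written as columns, given on sets $K^\pm$
as in Lemma~\ref{cartan}. Statement (B) on $K^0$ gives $e^-=ge^+$ with
$g\equiv1\bmod t$. Then $g^-e^-=g^+e^+$ is a lift on $K$.

For the last assertion, a good module is the union of the lattices
$t^{-k}\cN$, and cohomology on $K$ commutes with this union.
\end{proof}

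The same statements hold for right modules, by symmetry.

An {\em $r$-disc} is a compact set $P=\{z=0,\ \|w\|\le1\}$, where
$(z,w)\in\C^{m-r}\times\C^r$ are holomorphic coordinates defined near $P$.
Its boundary $\partial P$ is covered by the product sets
$K_i=P\cap\{|w_i|=1\}$. Put $K_I=\bigcap_{i\in I}K_i$ and let
$(C^\bullet,\delta)$ be the \v Cech complex of this cover. For small
$\rho>0$ let $\psi$ now be the continuous function equal to $0$ on
$(-\infty,-\rho]$, to $1$ on $[-\rho/2,\infty)$, and affine in between. Then
\[
\omega_I=\psi(-\|z\|)\prod_{i=1}^r\psi(1-|w_i|)\prod_{i\in I}\psi(|w_i|-1)
\]
is a weight on a neighborhood $V_I$ of $K_I$, and $\omega_I$ decreases as
$I$ grows.

\begin{lem}\label{laurent}
There are operators $\pi$ and $h$ on $C^\bullet(\cO)$, of degrees $0$ and
$-1$, such that $\pi$ projects $C^0$ onto $\cO(P)$, $\pi$ vanishes in
positive degrees, and
\[
1-\pi=\delta h+h\delta\qquad\text{in degrees }\le r-2 .
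\]
They preserve $\bigoplus_I\cO(V_I)$ and are bounded for the norms
$|\ |_k$, uniformly in $k$.
\end{lem}

\begin{proof}
Decompose Laurent series according to the set $J$ of variables $w_i$ which
have a negative exponent. This splits the complex. The $J$-component
consists of the cochains $(c_I)_{I\supset J}$ with values in one fixed
space. If $J\ne\{1,\dots,r\}$, choose $i\notin J$ and put $(hc)_I=c_{iI}$
in the alternating notation. For $J\ne\emptyset$ this is a contraction, and
we put $\pi=0$. For $J=\emptyset$ it is a homotopy to $\pi c=c_i$.
The component $J=\{1,\dots,r\}$ lies in degree $r-1$, and there we put
$h=\pi=0$.

For the bounds, let $i\in I$ and split $f\in\cO(V_I)$ as $f_++f_-$
according to the sign of the exponent of $w_i$. Cauchy's integral over
$|w_i|=1+\rho/2$ bounds $f_+$ for $|w_i|\le1$. The integral over
$|w_i|=1-\rho/2$ bounds $f_-$ for $|w_i|\ge1$. On both circles the factors
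of the weight which involve $w_i$ equal $1$, so the constants do not depend
on $k$. In the remaining regions use $f_\pm=f-f_\mp$.
\end{proof}

Applied to each coefficient, $\pi$ and $h$ act on the \v Cech complexes of
$\cE$, of $\hE$ and of $\cQ=\hE/\cE$. These complexes compute the cohomology
of $\partial P$, by \eqref{acyclic}. Hence
\begin{equation}\label{compact}
\oh^i_c(P-\partial P,\cF)=0\quad\text{for $i<r$ and $\cF=\cO,\cE,\hE,\cQ$.}
\end{equation}

\section{The reduction}

In this section we extend sections and morphisms. This reduces the first
three theorems to the existence of an extension in Theorem~\ref{hartogs}.

We call a sheaf of sets $\cS$ on an open subset of the chart
{\em $q$-Hartogs} if, for the $r$-discs $P$ in that open set, the map
$\cS(P)\to\cS(\partial P)$ is injective when $r\ge p-1$ and bijective when
$r=p$.

\begin{lem}\label{sections}
Let $\cM$ be a good module over $\cO$, $\cE$ or $\hE$ satisfying
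$(\mathrm G_q)$. Then $\cM$ is $q$-Hartogs, and so is $\chom(\cM',\cM)$ for
every good $\cM'$. In the case of $\cE$, a section of $\hM/\cM$ on an
$r$-disc $P$ with $r\ge p-1$ vanishes if it vanishes on $\partial P$.
\end{lem}

\begin{proof}
By Proposition~\ref{AB}, or its classical version, $\tau^{\le p-2}\D\cM$
is represented on $P$ by a complex of free modules of finite rank in
degrees $\le p-2$. So the complex $G$ of Lemma~\ref{hull} is represented by
free modules in degrees $\ge2-p$. By \eqref{compact},
$\oh^i_c(P-\partial P,G)=0$ for $i<r-p+2$. The triangle
$\cM\to G\to\tau^{\ge1}G$ shows that $\oh^i_c(P-\partial P,\cM)$ injects
into this group for $i=0,1$. This proves that $\cM$ is $q$-Hartogs.
For $\chom(\cM',\cM)$ use a presentation of $\cM'$ on $P$. For $\hM/\cM$
tensor the triangle with the flat right $\cE$-module $\cQ$.
\end{proof}

We need an elementary slicing fact. Let $Z\subset\C^m$ satisfy
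$\cH^{2l}(Z)=0$ and let $y\in\C^m$. Then
\begin{equation}\label{slice}
\text{almost every plane of codimension $l$ through $y$ avoids $Z-\{y\}$.}
\end{equation}
Indeed, if the Grassmannian has complex dimension $g$, the bad planes are
covered by countably many Lipschitz images of subsets of $Z\times\C^{g-l}$,
and $\cH^{2g}(Z\times\C^{g-l})=0$.

\begin{lem}\label{continuity}
Let $\Omega$ be open in the chart, let $Z\subset\Omega$ be closed, and let
$P\subset\Omega$ be a $p$-disc with center $x$. In {\rm(i)} and {\rm(ii)}
let $\cS$ be $q$-Hartogs on $\Omega-Z$, and take all sections off $Z$.
\begin{enumerate}
\item[(i)] If $\cH^{2q+2}(Z)=0$, two sections defined near $P$ which agree
near $\partial P$ agree near $x$.
\item[(ii)] If $\cH^{2q}(Z)=0$, every section defined near $\partial P$
agrees near $\partial P$ with a section defined near $P$.
\item[(iii)] Let $\cS$ be $q$-Hartogs on $\Omega$. If $\cH^{2q}(Z)=0$, or
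if $Z$ is analytic of dimension $\le q$, then $\cS=j_*j^{-1}\cS$.
\item[(iv)] If $\cS$ is $q$-Hartogs on $\Delta$, then $\cS(\Delta)=\cS(H)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $y\notin Z$ be close to $x$. By \eqref{slice}, $y$ lies on a
$(p-1)$-disc which avoids $Z$ and is close to $P\cap\{w_1=0\}$. The two
sections agree on its boundary, and hence at $y$.

(ii) Choose a small $\rho$ such that the given section $s$ is defined off
$Z$ near $\{\|z\|\le2\rho,\ 1-\rho\le\|w\|\le1+\rho\}$. Put
$V=\{\|z\|<\rho,\ \|w\|<1+\rho\}$. For $y=(z^0,w^0)\in V-Z$ and a
$q\times p$ matrix $\alpha$ with entries of modulus less than $\rho/(4p)$,
consider the $p$-disc
\[
\Pi(y,\alpha)=\{z=z^0+\alpha(w-w^0),\ \|w\|\le1+\rho\}.
\]
Call $\alpha$ admissible if this disc avoids $Z$. By \eqref{slice} the
admissible matrices form a dense open set. For admissible $\alpha$ the
section $s$ extends uniquely from the boundary to a section $s_{y,\alpha}$
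on $\Pi(y,\alpha)$. By uniqueness, one section on a neighborhood of this
disc represents $s_{y',\alpha'}$ for all $(y',\alpha')$ close to
$(y,\alpha)$.

Suppose that two admissible matrices differ only in the $i$-th column.
Their discs share the $(p-1)$-disc $\{w_i=w^0_i\}$, so the two extensions
have the same germ at $y$. After a small perturbation, any two admissible
matrices are joined by a chain of admissible matrices in which one column
changes at a time. So the germ of $s_{y,\alpha}$ at $y$ does not depend on
$\alpha$, and these germs define a section on $V-Z$. If $|w_i^0|>1-\rho$,
then $s$ is defined on the whole $(p-1)$-disc
$\Pi(y,\alpha)\cap\{w_i=w_i^0\}$, and so agrees with $s_{y,\alpha}$ at $y$.

(iii) Each $x\in Z$ is the center of arbitrarily small $p$-discs $P$ with
$P\cap Z=\{x\}$. A section defined off $Z$ extends uniquely from
$\partial P$ to $P$. By (i) the extension agrees with it near $x$.

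(iv) Extend a section from the boundaries of the discs
$\{z\}\times\{\|w\|\le r\}$, $b<r<1$. As in (ii), the extensions agree with
the given section on $H$, and they fit together by uniqueness.
\end{proof}

Lemmas \ref{sections} and \ref{continuity}(iv) give the full faithfulness
in Theorem~\ref{hartogs}. By part (iii), an $\cO$-module satisfying
$(\mathrm G_q)$ satisfies \eqref{gap}. Since coherent modules are locally
good, (iii) also applies to $\cM$ and $\chom(\cM',\cM)$ without any
goodness assumption.

\begin{proof}[Theorem \ref{hartogs} implies Theorem \ref{closed}]
Let $x\in Z$. Choose a small $p$-disc $P$ centered at $x$ with
$P\cap Z=\{x\}$. For small $\rho$, the part of $Z$ in
$\{\|z\|\le3\rho,\ \|w\|\le1+\rho\}$ lies in $\{\|w\|<1-\rho\}$.
Its projection to $\C^q$ is compact and has measure zero. Choose $z^1$
outside this projection with $\|z^1\|<\rho$. Then the polydisc
$\Delta=\{\|z-z^1\|<2\rho,\ \|w\|<1+\rho\}$ contains $P$, and it has a
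Hartogs figure $H$ which contains $\partial P$ and avoids $Z$.

Let $\cM'$ be the extension of $\cM|_H$ to $\Delta$. Apply
Lemma~\ref{continuity}(ii) to $\chom(\cM',\cM)$ and $\chom(\cM,\cM')$ on
$\Delta-Z$. The isomorphism near $\partial P$ and its inverse extend off
$Z$ to a neighborhood of $P$. By (i) they are inverse to each other near
$x$. By (iii) we get $j_*\cM\cong\cM'$ near $x$, and also the uniqueness.
\end{proof}

\begin{proof}[Theorem \ref{closed} implies Theorem \ref{main}]
Take $q=n-3$, so that $(\mathrm G_q)$ always holds. Full faithfulness is
Lemma~\ref{continuity}(iii), and good modules extend by
Theorem~\ref{closed}. The set $Z$ is nowhere dense in the support of the
extension, whose components have dimension at least $n-1$. So this support
is the closure of the given one, and holonomic modules have holonomic
extensions. By \cite[\S5.1]{KK}, a regular holonomic module has a global
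lattice, and a holonomic module which is regular on a dense open subset of
its support is regular. This gives the last assertion.
\end{proof}

\section{The formal case}

In this section we prove Theorem~\ref{hartogs} for $\hE$. Let $\cM$ be a
good $\hE$-module on $H$ satisfying $(\mathrm G_q)$. The figure $H$ is
exhausted by compact figures
\[
H_0=P_0\cap\{\|z\|\le a'\text{ or }\|w\|\ge b'\},\qquad
P_0=\{\|z\|\le r,\ \|w\|\le r\}.
\]
The main point is to produce sections.

\begin{prop}\label{generate}
On the interior of $H_0$ there is a morphism $\hE^{\,\nu}\to\cM$ whose
cokernel has support of dimension at most $q$.
\end{prop}

\begin{proof}
Put $A=\cO(P_0)=\cO(H_0)$. By Frisch's theorem \cite{F}, the ring of
holomorphic functions on a compact semianalytic Stein set is Noetherian.
This applies to $A$, and finitely generated $A$-modules correspond to
coherent sheaves on $P_0$. By the dimension of such a module we mean the
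dimension of the support of the sheaf.

\smallskip
{\em Step 1: the lattice.}
Take a lattice $\cN$ of $\cM$ near $H_0$. The map $\cN\to\cN^\sharp$
becomes an isomorphism when $t$ is inverted, so it is injective.
The $t$-torsion of $\cN^\sharp$ embeds in $\cN^\sharp/\cN$, and therefore
vanishes by Lemma~\ref{hull}(i) and (ii). Thus $\cN^\sharp$ is a lattice of
$\cM$, and we replace $\cN$ by it. Put $\cN_k=\cN/t^k\cN$ and $\cF=\cN_1$.

Let $\cY\subset\cF\cong t^{-1}\cN/\cN$ be a coherent submodule with support
of codimension $\ge p-1$. It has grade $\ge p$ over $\hR$. So
$\cext^1(\cY,\cN)=0$, and $\cY$ lifts locally to $t^{-1}\cN$. As there is
no $t$-torsion, $\cY=0$. Hence $\cF$ embeds in $\cF'=\cF^\sharp$, formed
over $\cO$, and $T=\Supp(\cF'/\cF)$ has dimension $\le q$. Let $j$ be the
inclusion of the complement of $T$. Then $\cF'=j_*j^{-1}\cF$.

By Theorem~\ref{siu} the sheaf $\cF'$ extends to $P_0$. By
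Lemma~\ref{hull} we may take an extension satisfying $(\mathrm G_q)$.
By Lemma~\ref{continuity}(iv) the module of sections of this extension is
$Y=\cF'(H_0)$. So $Y$ is finitely generated over $A$, and
\begin{equation}\label{extY}
\text{$\Ext^k_A(Y,A)$ has dimension $<q$ for $k\ge p-1$.}
\end{equation}

\smallskip
{\em Step 2: the obstructions.}
With $U$ running over the neighborhoods of $H_0$, put
\[
\Gamma_k=\varinjlim_U\Gamma(U-T,\cN_k),\qquad
W=\varinjlim_U\oh^1(U-T,\cF).
\]
Let $\Phi_k$ be the image of $\Gamma_k\to\Gamma_1=Y$. Let
$\beta_k\colon\Gamma_k\to W$ be the connecting map of the sequence
$0\to\cF\xrightarrow{t^k}\cN_{k+1}\to\cN_k\to0$, and let $B_k$ be its
image. Both maps are $\hR(P_0)$-linear, so $\Phi_k$ and $B_k$ are
$A$-modules. The kernel of $\Gamma_k\to\Gamma_1$ is $t\Gamma_{k-1}$, and
$\beta_k\circ t=\beta_{k-1}$. Hence $0=B_0\subset B_1\subset\cdots$ and
\begin{equation}\label{graded}
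B_k/B_{k-1}\cong
\Gamma_k/(t\Gamma_{k-1}+\operatorname{im}\Gamma_{k+1})
\cong\Phi_k/\Phi_{k+1}.
\end{equation}
In particular each $B_k$ is finitely generated. We will show that the
sequence $B_k$ is stationary.

The same construction with a point $x\in H_0$ in place of $H_0$ gives
$\cO_x$-modules $B_{k,x}\subset(R^1j_*j^{-1}\cF)_x$ and $\Phi_{k,x}$.
Here $\cF_x\subset\Phi_{k,x}\subset\cF'_x$. So \eqref{graded} shows that
$B_{k,x}$ is killed by a power of the ideal $\cI$ of $T$. It also shows
that the length of $B_{k,x}$ at a prime of height $p$ is at most that of
$(\cF'/\cF)_x$.

\smallskip
{\em Step 3: the map $B_k\otimes_A\cO_x\to B_{k,x}$ is injective.}
Generators $c_1,\dots,c_l$ of $B_k$ define an extension
$0\to\cF\to\cG\to\cO^l\to0$ on some $U-T$. It gives an exact sequence
\[
0\to\cF'\to j_*\cG\to\cO^l\xrightarrow{\ c\ }R^1j_*j^{-1}\cF .
\]
Near $H_0$ the image of $c$ is killed by some $\cI^s$. Since
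$\crhom(\cO/\cI^s,Rj_*j^{-1}\cF)=0$, we have
\[
\chom(\cO/\cI^s,R^1j_*j^{-1}\cF)\cong\cext^2(\cO/\cI^s,\cF'),
\]
and this sheaf is coherent. Hence $\ker c$ and $j_*\cG$ are coherent near
$H_0$. The sheaf $\cG$ satisfies $(\mathrm G_q)$, so $\cG$ and $j_*\cG$
satisfy \eqref{gap}. By Theorem~\ref{siu} and Cartan's Theorem A, $j_*\cG$
is generated by its sections over $H_0$. The images of these sections in
$A^l$ are relations among the $c_i$ in $W$. So the relations over $A$
generate the relations at $x$, as claimed.

\smallskip
{\em Step 4: a common annihilator.}
By Step 3 and \eqref{meets}, each $B_k$ has dimension $\le q$. Write $H_0$
as a finite union of products $Q$ of closed discs and annuli. The rings
$\cO(Q)$ are Noetherian, and lengths over them can be compared after the
flat base changes $\cO(Q)\to\cO_x$. By Steps 2 and 3, the sum of the
lengths of $B_k\otimes_A\cO(Q)$ at all primes of height $p$ is at most the
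same sum for $(\cF'/\cF)(Q)$. It is therefore constant for $k\ge k_0$, say.
For such $k$ the support of $B_k/B_{k_0}$ has dimension $<q$ along $H_0$.
By \eqref{meets}, $B_k/B_{k_0}$ has dimension $<q$.

Let $J\subset A$ be an ideal with $\dim A/J\le q$. We claim that there is
an $A$-linear injection
\begin{equation}\label{torsion}
\{c\in W\mid Jc=0\}\hookrightarrow\Ext^2_A(A/J,Y).
\end{equation}
Let $j'$ be the inclusion of the complement of $T$ and of the zero set of
$J$. Consider $C=\mathrm R\Gamma(H_0,Rj'_*j'^{-1}\cF')$. By \eqref{gap} we
have $\oh^0(C)=Y$ and $W\subset\oh^1(C)$. A free resolution of $A/J$ is
exact as a complex of sheaves off the zero set of $J$, so
$\RHom_A(A/J,C)=0$. Hence $\Hom_A(A/J,\oh^1(C))\cong\Ext^2_A(A/J,Y)$, which
proves the claim.

Let $I$ be the product of the annihilators of the modules in \eqref{extY}.
If $\dim A/J<q$, then $I$ kills $\Ext^2_A(A/J,Y)$. To see this, write
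\[
\RHom_A(A/J,Y)=\RHom_A\bigl(\RHom_A(Y,A),\RHom_A(A/J,A)\bigr).
\]
The complex $\RHom_A(A/J,A)$ lies in degrees $\ge p+1$. So only the modules
$\Ext_A^k(Y,A)$ with $k\ge p-1$ contribute in degree two.

Now let $f\in\Ann B_{k_0}$ and $k\ge k_0$. The module $fB_k$ is a quotient
of $B_k/B_{k_0}$, so it has dimension $<q$. By \eqref{torsion} it is killed
by $I$. Thus the ideal $J=I\cdot\Ann B_{k_0}$ kills every $B_k$, and
$\dim A/J\le q$.

\smallskip
{\em Step 5: conclusion.}
By \eqref{torsion}, all the $B_k$ lie in one finitely generated module.
So they are stationary, and by \eqref{graded} there is $k_1$ with
$\Phi_k=\Phi_{k_1}$ for $k\ge k_1$. Moreover $Y/\Phi_{k_1}$ has dimension
$\le q$.

The image of $\Gamma_l\to\Gamma_k$ is independent of $l\ge k+k_1-1$.
Indeed, for any $l'\ge l$ an element of $\Gamma_l$ differs from the image
of an element of $\Gamma_{l'}$ by an element of $t\Gamma_{l-1}$, and we can
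use induction on $k$. By this Mittag-Leffler property, generators of
$\Phi_{k_1}$ lift to $\varprojlim\Gamma_k$. As $\cN$ is complete, we obtain
sections of $\cN$ on the interior of $H_0$, off $T$. By
Lemma~\ref{continuity}(iii) they extend across $T$ as sections of $\cM$.
By Nakayama's lemma they generate $\cM$ outside $T$ and the support of
$Y/\Phi_{k_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hartogs} for $\hE$]
Let $\cM_1$ and $\cM_2$ be the kernel and the image of the morphism in
Proposition~\ref{generate}. For $k\ge p-1$ we have
$\cext^k(\cM_1,\hE)=\cext^{k+1}(\cM_2,\hE)$ and an exact sequence
\[
\cext^{k+1}(\cM,\hE)\to\cext^{k+1}(\cM_2,\hE)\to\cext^{k+2}(\cM/\cM_2,\hE).
\]
So the good module $\cM_1$ satisfies $(\mathrm G_q)$, and the proposition
applies to it. On a slightly smaller open figure $H'$, with polydisc
$\Delta'$, we obtain a complex $\hE^{\,\mu}\to\hE^{\,\nu}\to\cM\to0$ which
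is exact off an analytic set of dimension $\le q$. The first arrow extends
to $\Delta'$ by Lemma~\ref{continuity}(iv). Let $\cM'$ be its cokernel.
Then $\cM'^\sharp$ is good and satisfies $(\mathrm G_q)$. On $H'$ it is
isomorphic to $\cM$ off that analytic set, and hence everywhere by
Lemma~\ref{continuity}(iii). Finally let $H'$ exhaust $H$. The extensions
glue, by full faithfulness.
\end{proof}

\section{Convergent case}

In this section we deduce Theorem~\ref{hartogs} for $\cE$ from the formal
case. Let $\hM$ now be any good $\hE$-module. A {\em convergent structure}
on $\hM$ over an open set is a coherent $\cE$-submodule $\cM$ with
$\hE\otimes_\cE\cM=\hM$. It is good by \eqref{intersect}. By faithful
flatness it satisfies $(\mathrm G_q)$ if and only if $\hM$ does.
The convergent structures form a sheaf of sets $\cS$.

\begin{prop}\label{comparison}
If $\hM$ satisfies $(\mathrm G_q)$, then $\cS$ is $q$-Hartogs.
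\end{prop}

This implies Theorem~\ref{hartogs}. Given $\cM$ on $H$, we extend $\hM$ to
$\Delta$ by the formal case. Then $\cM$ is a section of $\cS$ over $H$, and
it extends to $\Delta$ by Lemma~\ref{continuity}(iv).

The injectivity in Proposition~\ref{comparison} follows from
Lemma~\ref{sections}. Indeed, let two structures $\cM_1$ and $\cM_2$ on a
disc of dimension $\ge p-1$ agree on its boundary. Generators of $\cM_1$
then map to zero in $\hM/\cM_2$, and by symmetry $\cM_1=\cM_2$.
For the surjectivity we first treat a special case.

\begin{lem}\label{gauge}
Let $P$ be a $p$-disc on which $\cext^k(\hM,\hE)=0$ for all $k\ge p-1$.
Then every convergent structure $\cM$ on $\partial P$ extends to $P$.
\end{lem}

\begin{proof}
{\em Step 1: a short resolution.}
Resolve a lattice of $\hM$ by free $\hR$-modules on $P$. The $m$-th syzygy
has no $t$-torsion, and its reduction modulo $t$ is a vector bundle on $P$,
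hence trivial. By Proposition~\ref{AB}(A) and Nakayama's lemma this syzygy
is free. So $\hM$ has a finite free resolution
$0\to F_l\to\dots\to F_0$ on $P$.

If $l\ge p-1$, the dual of $F_l\to F_{l-1}$ is surjective, and by
Proposition~\ref{AB} the map $F_l\to F_{l-1}$ has a left inverse.
For $l\ge2$ we then obtain the shorter resolution
$0\to F_{l-1}\to F_{l-2}\oplus F_l\to\cdots$. If $l=1$, so that $p=2$, the
module $\hM\oplus F_1$ is free, and it is enough to treat this sum. Indeed,
by Lemma~\ref{sections} its projector onto $\hM$ preserves a convergent
structure on $P$ as soon as it does so on $\partial P$.

We may thus assume that we have a resolution
$e\colon(\hE\otimes L,d)\to\hM$, where $L$ is a finite dimensional graded
vector space in degrees $2-p,\dots,0$. Multiplying the bases by powers of
$t$, we arrange that the entries of $d$ lie in $t\hR(P)$.

Let $\fg$ be the \v Cech complex, for the cover $(K_i)$ of $\partial P$, of
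the graded algebra of endomorphisms of $\cR\otimes L$. It is a differential
graded algebra under $\delta$ and the cup product, graded by total degree.
Define $\hg$ in the same way. For $u\in1+t\hg^0$ define $a\in t\hg^1$ by
\begin{equation}\label{equiv}
\delta u+au=ud .
\end{equation}
Then $\delta a+a^2=0$. We write $a^{(l)}$ for the part of \v Cech degree
$l$, and $u_i$ for the component of $u$ on $K_i$.

\smallskip
{\em Step 2: one can choose $u$ so that $a\in t\fg^1$ and $eu_i^{-1}$ maps
$\cE\otimes L^0$ onto $\cM$ for all $i$.}
Let $\cY$ be a good $\cE$-module on $K_i$ and let
$\varphi\colon\hE^{\,\nu}\to\hY$ be surjective. Apply \eqref{intersect} to
the lattice $\varphi(t\hR^\nu)$. With Proposition~\ref{AB}(B) this gives
\[
\hY(K_i)=\cY(K_i)+\varphi\bigl(t\hR(K_i)^\nu\bigr).
\]
So there is a matrix $v\equiv1\bmod t$ over $\hR(K_i)$ such that
$\varphi v$ maps $\cE^\nu$ into $\cY$. It maps onto $\cY$ by faithful
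flatness. Apply this first to $e$ and then to the successive kernels.
We obtain $u_i$ such that $d_i=u_idu_i^{-1}$ is convergent and
$eu_i^{-1}\colon(\cE\otimes L,d_i)\to\cM$ is a resolution on $K_i$.
Start with $u=(u_i)$, so that $a^{(0)}=(d_i)$.

Suppose that $a^{(0)},\dots,a^{(l-1)}$ are convergent, where $l\ge1$.
The equation $\delta a+a^2=0$ shows that $[a^{(0)},a^{(l)}]$ is convergent.
So, for $I=(i_0<\dots<i_l)$, the class of $a_I$ modulo convergent matrices
is a cocycle of degree $1-l$ in
\[
\Hom^\bullet_{\cE(K_I)}
\bigl((\cE(K_I)\otimes L,d_{i_l}),\,(\cQ(K_I)\otimes L,d_{i_0})\bigr).
\]
By Proposition~\ref{AB} this complex computes
$\Ext^\bullet_{\cE(K_I)}\bigl(\cM(K_I),(\hM/\cM)(K_I)\bigr)$.
If $l\ge2$, the cocycle has negative degree and so is a coboundary.
If $l=1$, then $a_I=u_{i_0}u_{i_1}^{-1}-1$, and its cohomology class is the
composition $\cM\to\hM\to\hM/\cM$, which is zero.

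Since $\cQ=t\hR/t\cR$, we find $b\in t\hg^0$ of \v Cech degree $l$ such
that $a^{(l)}-[a^{(0)},b]$ is convergent. Replacing $u$ by $(1+b)u$
replaces $a^{(l)}$ by this element. It does not change the $u_i$ or the
lower components of $a$. Induction on $l$ completes the step.

\smallskip
{\em Step 3: normalization.}
From now on $a$ is fixed. Choose the neighborhoods $V_I$ of
Lemma~\ref{laurent} so small that $a$, $u$ and $d$ are defined near their
closures. The following two operations preserve \eqref{equiv} and the maps
$eu_i^{-1}$.
\begin{enumerate}
\item For an automorphism $v=1+c$ of $\hR\otimes L$ on $P$, of degree zero
and with $c\equiv0\bmod t$, replace $(u,d,e)$ by $(uv,v^{-1}dv,ev)$.
\item For $b\in t\hg^{-1}$ and $v=1+\delta b+[d,b]$, replace $u$ by $uv$.
\end{enumerate}
For the second, note that $\delta v+[d,v]=0$ and that $ev_i=e$ on
$\hE\otimes L^0$.

Write $u=1+s$. Because $L$ lies in degrees $2-p,\dots,0$, the element $s$
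has components only in \v Cech degrees $\le p-2$. Lemma~\ref{laurent}
therefore gives
\[
s-h\delta s=\pi s+\delta hs .
\]
Suppose that this vanishes modulo $t^k$, where $k\ge1$, and let $s_kt^k$ be
the term of order $k$ in $s$. Perform the two operations with
$c=-(\pi s_k)t^k$ and $b=-(hs_k)t^k$. As $s$ and $d$ are divisible by $t$,
the effect modulo $t^{k+1}$ is to subtract from $s$ the $\delta$-closed
element $(\pi s_k+\delta hs_k)t^k$. Afterwards $s-h\delta s$ vanishes
modulo $t^{k+1}$. All coefficients remain defined on the sets $V_I$, so the
process converges $t$-adically. We may therefore assume that $s=h\delta s$.

\smallskip
{\em Step 4: convergence.}
Put $y=a+as-sd$. Equation \eqref{equiv} reads $\delta s=d-y$. Applying $h$
and $\pi$ gives $s=-hy$ and $d=\pi y$. Hence
\[
y=a-a\,(hy)+(hy)(\pi y).
\]
This equation determines $y\in t\hg^1$ order by order. Use the norms
$\|\ \|_\varepsilon$ with the weights $\omega_I$. By Lemmas \ref{norm} and
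\ref{laurent}, the product and the operators $h$ and $\pi$ are bounded
uniformly for small $\varepsilon$, while $\|a\|_\varepsilon\to0$.
The contraction principle gives a solution of finite norm, which must be
$y$. So $y$, $u$ and $d$ are convergent. Then $\oh^0(\cE\otimes L,d)$ is a
convergent structure on $\hM$ over $P$. It equals $\cM$ on each $K_i$,
because $e=(eu_i^{-1})u_i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{comparison}]
We use induction on $q\ge0$. Let $Z$ be the union of the supports of the
modules $\cext^k(\hM,\hE)$ with $k\ge p-1$. By $(\mathrm G_q)$ it has
dimension at most $q-1$. By Lemma~\ref{gauge}, $\cS$ is $q$-Hartogs off
$Z$. If $q=0$, then $Z$ is empty and we are done. Otherwise let a
convergent structure be given on the boundary of a $p$-disc $P$.
By Lemma~\ref{continuity}(ii) it extends, off $Z$, to a neighborhood of
$P$. By induction $\cS$ is $(q-1)$-Hartogs. So
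Lemma~\ref{continuity}(iii), with $q-1$ in place of $q$, extends the
structure uniquely across $Z$.
\end{proof}

This completes the proofs of Theorems \ref{main}, \ref{closed} and
\ref{hartogs}.

\section{Two counterexamples}

In this section we prove Theorem~\ref{sharp}. For (a) we twist a module by
an automorphism of order one along a loop on an elliptic curve, and then
contract the curve. We use the direct image theorem
\cite[Chapter II, \S3.5]{SKK}, which says the following. Let
$f\colon Y\to X$ be holomorphic, with induced maps
$T^*Y\xleftarrow{\rho}Y\times_XT^*X\xrightarrow{\varpi}T^*X$. Let $\cY$ be
a coherent $\cE_Y$-module defined near $\rho(\varpi^{-1}U)$, where $U$ is
open in $T^*X$. If $\varpi$ is finite over $U$ on $\rho^{-1}\Supp\cY$, then
$f_+\cY=\varpi_*(\cE_{X\leftarrow Y}\otimes_{\rho^{-1}\cE_Y}\rho^{-1}\cY)$
is coherent on $U$.

\begin{proof}[Proof of Theorem \ref{sharp}{\rm(a)}]
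Let $C=\C/(\Z+i\Z)$, with coordinate $c$, and let $\cL$ be a line bundle of
large degree on $C$. Let $Y$ be the total space of
$\cL^{-1}\oplus\cL^{-1}$. The functions on $Y$ which are linear on the
fibers form a very ample linear system on the surface
$C\times\mathbb P^1$. Take $n$ general members $f_1,\dots,f_n$. They are
linearly independent, and $f_n$ does not vanish identically on any fiber.
Since $n\ge4$, they map the surface finitely and birationally onto its
image in $\mathbb P^{n-1}$. So $f\colon Y\to X=\C^n$ is proper, $f^{-1}(0)$
is the zero section, and the other fibers are finite. Outside a conic
proper analytic subset of $f(Y)$, the map $f$ is a closed embedding.

Let $\cV\subset Y$ be the line subbundle $\{f_n=0\}$. We view sections of
$Y\to C$ as vertical vector fields which are constant on the fibers.
Put $\cY^0=\cE_Y/\cE_Yv$, where $v$ is a local generator of $\cV$.
Over the annulus $|\re c|<1/3$ choose a section $w$ with $f_n(w)=1$.
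It commutes with $v$, so right multiplication by $w$ is an endomorphism
$\theta$ of $\cY^0$. It is invertible where the symbol of $w$ is nonzero.
Remove from $T^*Y$ the zero section, and the zeros of this symbol over
$|\re c|\le1/4$. On the remaining open set, glue $\cY^0$ over
$\{|\re c|<1/4\}$ to $\cY^0$ over $\{\re c\notin\Z\}$. Use the identity over
$-1/4<\re c<0$ and $\theta$ over $0<\re c<1/4$. This gives a coherent module
$\cY$.

Let $o=(0;dx_n)\in P^*X$. If $\xi$ is close to $dx_n$, all the covectors
$f^*\xi$ lie in the domain of $\cY$. Such a covector belongs to $\Supp\cY$
exactly when it lies over a zero of the section
$\sum_{i<n}\xi_if_i|_\cV$ of $\cV^{-1}$. If this section vanishes
identically, then $\sum_{i<n}\xi_if_i$ is $f_n$ times a holomorphic
function on $C$, which is constant. Then $\xi_1=\dots=\xi_{n-1}=0$.
So the finiteness condition holds on a punctured neighborhood of $o$, and
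$\cM=f_+\cY$ is coherent there.

Suppose that $\cM$ has a coherent extension. Then it has a lattice $\cN$ on
a smaller punctured neighborhood. Choose a loop $y(s)$, $s\in\mathbb R/\Z$,
close to the zero section, which lies in the locus where $f$ is an
embedding and along which $\re c$ winds once. The loop
$\gamma(s)=(f(y(s));dx_n)$ lies in the support of $\cM$ and in the domain
of $\cN$.

Near $\gamma$ the untwisted module $\cM^0=f_+\cY^0$ has, in suitable local
coordinates, the form $\cE/(\cE\partial_1+\cE x_4+\dots+\cE x_n)$.
The generator is determined by that of $\cY^0$ up to an invertible
function. So it spans a lattice $\cN^0$ defined near the whole of $\gamma$.
The quotient $\cN^0/t\cN^0$ is a line bundle on the support, which is
smooth, and $\theta\cN^0=t^{-1}\cN^0$. Identify $\cM$ with $\cM^0$ along
the universal cover of $\gamma$, and let $k(s)$ be the least integer $k$
with $\cN\subset t^{-k}\cN^0$ at $\gamma(s)$. A section of a line bundle
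which has a nonzero germ at a point has nonzero germs at all nearby points.
Hence $k(s)$ is locally constant. But the gluing by $\theta$ gives
$k(s+1)=k(s)\pm1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}{\rm(b)}]
Write $\cM(a,b)$ for the quotient of $\cE$ by the left ideal generated by
$a$, $b$, $\partial_3,\dots,\partial_{n-1}$ and $x_n$. Put
\[
\cM'=\cM(x_1,x_2\partial_2),\quad \cM''=\cM(\partial_1,\partial_2),\quad
Z=\{x_1=x_2=x_n=0,\ \eta=0\}.
\]
The supports of $\cM'$ and $\cM''$ meet in
$\Sigma=\{x_1=x_n=0,\ \eta=0\}$. Where $x_2\ne0$ we have an exact sequence
\[
0\to\cM'\xrightarrow{\ 1\mapsto\partial_1\ }
\cM(x_1\partial_1,\partial_2)\to\cM''\to0 .
\]
It splits uniquely off $\Sigma$. Glue it to the split sequence on the
complement of $\Sigma$. We obtain a regular holonomic extension $\cM$ of
$\cM''$ by $\cM'$, defined off $Z$. It does not split at any point of
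$\Sigma-Z$, because there the generator $u$ of $\cM'$ is not in
$\partial_1\cM'$.

Suppose that $\cM$ extends across a point of $Z$. The two morphisms extend
by Lemma~\ref{continuity}(iii) with $q=n-3$. The sequence remains exact,
since no nonzero coherent module is supported on $Z$. So it suffices to
show that $\cext^1(\cM'',\cM')$ vanishes at the points of $Z$.

This group is the first Koszul cohomology of
$\partial_1,\dots,\partial_{n-1},x_n$ acting on the stalk of $\cM'$.
An element of the stalk is uniquely of the form
$f(\eta_1,x_2)u+g(\eta_1,\eta_2)\partial_2u$, where the symbols $f$ and $g$
also depend on $x_3,\dots,x_{n-1}$ and $t$. The operator $\partial_1$ is
multiplication by $\eta_1/t$, so it is injective. On its cokernel
$\partial_2$ acts by
\[
(f,g)\mapsto\bigl(\partial f/\partial x_2,\ f|_{x_2=0}+\eta_2g/t\bigr),
\]
which is also injective. Hence the Koszul cohomology vanishes in degrees
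$0$ and $1$.
\end{proof}

\section{Open problems}

We end with two questions which our arguments leave open. The estimates of
Section 3 use a single symbol calculus on the whole polydisc. This is why
the figure in Theorem~\ref{hartogs} is required to lie in a chart.

\begin{prob}
Does Theorem \ref{hartogs} hold for every holomorphically embedded polydisc
in $P^*X$?
\end{prob}

For $\cO$-modules, Siu \cite{Si2} proves extension from the ring
$\{\|w\|>b\}$ assuming only that sufficiently many restrictions to the
slices $\{z=\mathrm{const}\}$ extend. A microlocal version would give a
criterion in the borderline case of Theorem~\ref{sharp}(b).

\begin{prob}
Is there such a slice criterion for good $\cE$-modules satisfying
$(\mathrm G_q)$?
\end{prob}

\end{document}
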